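\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\GH}{\mathsf{GH}}
\newcommand{\PlGH}{\mathsf{Pl\text{-}GH}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\parP}{\oplus\mathrm{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\acc}{\operatorname{acc}}

\title{Hadamard Lattices and the Failure of Dichotomy for\\ Graph Homomorphisms on the Torus and the Pinned Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The partition function of a fixed symmetric matrix is either polynomial-time computable or \#P-hard on general graphs. For nonnegative matrices the same holds on planar graphs, on every fixed surface, and with any fixed number of pinned vertices. We show that this dichotomy fails once negative entries are allowed. We construct one symmetric matrix with entries in $\{-1,0,1\}$ whose partition function is tractable on planar graphs, but is neither tractable nor \#P-hard (1) on toroidal graphs, and (2) on planar graphs with four pinned vertices. The assumptions are that the polynomial hierarchy does not collapse and that $\mathrm E\neq\oplus\mathrm E$.

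The matrix is built from a Hadamard matrix. Orthogonality reduces every input to square lattices with boundedly many singular points. These have descriptions of logarithmic length, so the problem has polynomial-size circuits. We then design the Hadamard matrix so that the leading $2$-adic digits of its partition function on a lattice count the solutions of a prescribed local rule. This makes both problems hard for all unary languages in $\parP$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A homomorphism between two graphs is a map of their vertex sets that carries edges to edges. If the adjacency matrix of the target is replaced by an arbitrary symmetric matrix $M$, the number of homomorphisms from $G=(V,E)$ becomes the \emph{partition function}
\[
Z_M(G)=\sum_{\sigma}\ \prod_{uv\in E}M_{\sigma(u)\sigma(v)},
\]
where $\sigma$ ranges over the maps from $V$ to the index set of $M$. We write $\GH(M)$ for the problem of computing $Z_M(G)$ from $G$, and $\PlGH(M)$ for its restriction to planar graphs.

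On general graphs, $\GH(M)$ is always in $\FP$ or \#P-hard. This was proved for $0$--$1$ matrices by Dyer and Greenhill~\cite{DG}, for nonnegative matrices by Bulatov and Grohe~\cite{BG}, for real matrices by Goldberg, Grohe, Jerrum and Thurley~\cite{GGJT}, and for complex matrices by Cai, Chen and Lu~\cite{CCL}. Zhou~\cite{Zhou} has recently extended the dichotomy to complex Holant problems on every finite domain.

In the plane there is a further source of tractability, the FKT algorithm~\cite{Kasteleyn,TF} together with Valiant's holographic transformations~\cite{ValiantHolo}. For Boolean \#CSP it is the only one~\cite{CaiFu}. After work on small domains~\cite{CM23,CM24} and on matrices whose diagonal can be separated by gadgets~\cite{CMY}, Cai and Tang~\cite{CT} and, independently, Liu and Meng~\cite{LM} classified $\PlGH(M)$ for all nonnegative $M$. The new tractable cases are the tensor products of Ising matrices. For planar problems with tensors of unbounded arity, Whistler~\cite{Whistler} showed that tractability is undecidable unless $\FP=\#\mathrm P$. Each problem in his families is still either tractable or \#P-hard.

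The nonnegative classification is stable under small changes to planarity. The FKT algorithm works on any fixed surface~\cite{GL,Tesler}, and Liu and Meng note that the classification persists at bounded genus. It also persists when a bounded number of vertices are \emph{pinned} to prescribed colors, which is how correlation functions are computed (Appendix~\ref{app:nonneg}). On general graphs, allowing signs made the tractability criterion more involved but left the dichotomy intact. So one would expect a dichotomy for real matrices on every surface, with or without a few pins. We prove that there is none.

An intermediate problem must meet two opposing requirements. First, it must escape the usual hardness proofs. These repeat a planar edge gadget many times and then interpolate, so every such gadget has to be harmless. Second, it must still perform a nontrivial computation. Ladner's diagonalization~\cite{Ladner} does not provide this, since it gives no way to turn a language into a single fixed matrix.

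Hadamard matrices meet the first requirement. Let $H$ be a symmetric Hadamard matrix, and multiply it by two small tensor factors that vanish unless the input is bipartite with even degrees. Parallel edges cancel because $H_{xy}^2=1$, and vertices of degree two can be contracted because the rows of $H$ are orthogonal. By Euler's formula these moves erase every planar input. This is the mechanism behind the quantum isomorphism of Hadamard graphs, found by Chan and Martin~\cite{ChanMartin} and by Gromada~\cite{Gromada}, and we claim no novelty for the planar case. On other surfaces, or in the presence of pins, some inputs survive. We show that the survivors are square lattices with boundedly many singular points, and that there are only polynomially many of them up to a given size. Hence the problem has polynomial-size circuits (Section~\ref{sec:upper}).

The second requirement is the main difficulty. A lattice carries no input beyond its dimensions. Problems of this kind can be hard for classes of unary languages~\cite{ValiantEnum,GI,BVGS}, but the known proofs forbid unwanted configurations or penalize them by real weights. In a Hadamard matrix every entry has modulus one. We penalize them $2$-adically instead. Given any local labeling rule, we construct a Hadamard matrix for which the legal labelings give the leading $2$-adic term of the partition function, and all other terms are divisible by a higher power of two (Section~\ref{sec:2adic}). We then choose a rule whose legal labelings are computations (Sections~\ref{sec:lattices} and~\ref{sec:rule}).

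Let $\GH_{\Sigma,\kappa}(M)$ be the problem of computing $Z_M$ on graphs that embed in the surface $\Sigma$ and have at most $\kappa$ pinned vertices. Let $\parP_1$ be the class of unary languages in $\parP$. The following theorem is unconditional.

\begin{theorem}\label{thm:main}
There is a symmetric matrix $M$ with entries in $\{-1,0,1\}$ such that:
\begin{enumerate}
\item $\GH_{\Sigma,\kappa}(M)$ is in $\FP/\mathrm{poly}$ for every surface $\Sigma$ and every $\kappa$. It is in $\FP$ on the sphere for $\kappa\le2$, and on the projective plane for $\kappa\le1$.
\item Computing $Z_M$ on toroidal graphs without pins is $\parP_1$-hard.
\item Computing $Z_M$ on planar graphs with four pinned vertices is $\parP_1$-hard.
\end{enumerate}
\end{theorem}

\begin{theorem}[Failure of dichotomy for real symmetric matrices]\label{thm:nodichotomy}
Assume that the polynomial hierarchy does not collapse and that $\mathrm E\ne\oplus\mathrm E$. Let $M$ be the matrix of Theorem~\ref{thm:main}. Then $\GH_{\Sigma,\kappa}(M)$ is neither in $\FP$ nor \#P-hard, and is not even NP-hard, in each of the following cases:
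\begin{enumerate}
\item $\Sigma$ is any surface other than the sphere, the projective plane and the Klein bottle, and $\kappa\ge0$;
\item $\Sigma$ is any surface, including the sphere, and $\kappa\ge4$.
\end{enumerate}
\end{theorem}

Under these assumptions $\GH(M)$ is \#P-hard on general graphs, by~\cite{GGJT}. So one matrix is tractable on the sphere, intermediate on the torus, and hard in general. To our knowledge this is the first intermediate partition function of a real symmetric matrix on a minor-closed class. For a concrete consequence, a polynomial-time algorithm for either problem in Theorem~\ref{thm:main}(2),(3) would factor $2^n-1$ in time polynomial in $n$.

The results have two limits. We do not classify $\PlGH(M)$ itself, without pins, for real or complex $M$. Theorem~\ref{thm:nodichotomy} shows that such a classification cannot extend to the torus or to four-point functions. Also, $\mathrm E\ne\oplus\mathrm E$ is a stronger assumption than $\FP\ne\#\mathrm P$. Some assumption on unary inputs is necessary for our matrices, since they all become tractable on every surface if $\#\mathrm P_1\subseteq\FP$ (Theorem~\ref{thm:upper}).

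\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and Notations}

Graphs are finite undirected multigraphs. Surfaces are closed and connected, and the \emph{Euler genus} of $\Sigma$ is $\gamma=2-\chi(\Sigma)$. A \emph{pinned graph} prescribes the colors of some of its vertices, and $Z_M(G)$ then sums over the colors of the other vertices. With or without pins,
\[
Z_{A\otimes B}(G)=Z_A(G)\,Z_B(G),
\]
where a pin for $A\otimes B$ is read as a pin for each factor.

A \emph{Hadamard matrix} of order $q$ is a matrix $H\in\{1,-1\}^{q\times q}$ with $HH^{\mathsf T}=qI$.

\begin{definition}\label{def:MH}
For a symmetric Hadamard matrix $H$, let
\[
M_H=X\otimes Y\otimes H,\qquad
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Y=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
\end{definition}

The value $Z_X(G)$ counts the proper $2$-colorings that extend the pins. The matrix $Y$ has rank one, so $Z_Y(G)$ is a product over the vertices. An unpinned vertex $v$ contributes $1+(-1)^{\deg v}$, and a pinned vertex contributes a sign. Both values are computable in polynomial time. Their product vanishes unless $G$ is bipartite and every unpinned vertex has even degree. We call such a graph \emph{even}.

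\subsection{Complexity Classes}

A language is in $\parP$ if membership is given by the parity of the number of accepting paths of a polynomial-time nondeterministic machine. The classes $\parP_1$ and $\#\mathrm P_1$ are the restrictions of $\parP$ and \#P to unary inputs. The classes $\mathrm E$ and $\oplus\mathrm E$ are defined like P and $\parP$, with time $2^{O(n)}$. Hardness always refers to polynomial-time Turing reductions.

Writing the input in unary shows that $\parP_1\subseteq\mathrm P$ implies $\mathrm E=\oplus\mathrm E$, as in~\cite{Book}. The bits of the sorted prime factorization of $2^n-1$ form a language in $\parP_1$, because the factorization is a unique witness that can be checked in polynomial time.

\subsection{Known Results}

\begin{theorem}[Karp--Lipton~\cite{KL}]\label{thm:KL}
If $\mathrm{NP}\subseteq\mathrm P/\mathrm{poly}$, then the polynomial hierarchy collapses.
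\end{theorem}

\begin{theorem}[Mohar~\cite{Mohar}]\label{thm:Mohar}
For each fixed surface, a polynomial-time algorithm decides whether a graph embeds in it and finds an embedding if one exists.
\end{theorem}

Given an embedding of a connected graph, we may cap each facial walk by a disc. This gives a cellular embedding and does not increase the Euler genus.

\section{Hadamard Partition Functions on a Surface}\label{sec:upper}

In this section $H$ is any symmetric Hadamard matrix of order $q$. We first reduce the input by local moves. We then show that what remains is determined by $O(\log n)$ bits, which gives the upper bounds in Theorem~\ref{thm:main}.

\subsection{Local Reductions}

\begin{definition}
A pinned graph is \emph{reduced} if it is simple and bipartite, has no isolated vertex, and every unpinned vertex has degree at least four.
\end{definition}

\begin{lemma}\label{lem:reduce}
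Given an even pinned graph $G$, in polynomial time we can either conclude that $Z_H(G)=0$, or find an integer $j\ge0$ and a reduced graph $G'$ with $Z_H(G)=q^jZ_H(G')$. The graph $G'$ is a minor of $G$ and has no more pins than $G$.
\end{lemma}

\begin{proof}
Apply the following moves for as long as possible.
\begin{enumerate}
\item Delete two parallel edges. The value is unchanged because $H_{xy}^2=1$.
\item Delete an isolated vertex. This gives a factor $q$ if it is unpinned, and a factor $1$ otherwise.
\item Contract both edges at an unpinned vertex of degree two with distinct neighbors. This gives a factor $q$, because $\sum_zH_{xz}H_{zy}$ is $q$ for $x=y$ and $0$ otherwise. The merged vertex inherits any pin on the two neighbors. If they have different pins, the value is zero.
\end{enumerate}
Each move makes the graph smaller and keeps it even. When no move applies, the graph is simple and no unpinned vertex has degree zero or two.
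\end{proof}

\begin{lemma}\label{lem:euler}
Let $G$ be a connected reduced graph with at least three vertices and at most $\kappa$ pins, cellularly embedded in a surface of Euler genus $\gamma$. Then
\begin{equation}\label{eq:euler}
\sum_{v}(\deg v-4)+\sum_{f}(|f|-4)=4\gamma-8,
\end{equation}
where $|f|$ is the length of the face $f$. The positive terms have total at most $4\gamma+3\kappa-8$. In particular, $4\gamma+3\kappa\ge8$.
\end{lemma}

\begin{proof}
The left side is $4|E|-4|V|-4|F|=-4\chi$. Every face has length at least four, since $G$ is connected, simple and bipartite, and is not a single edge. So only pinned vertices give negative terms, and each gives at least $-3$.
\end{proof}

\subsection{Short Descriptions of Reduced Graphs}

The decomposition in the next proof is the motorcycle graph of Eppstein, Goodrich, Kim and Tamstorf~\cite{EGKT}.

\begin{lemma}\label{lem:short}
Fix $\Sigma$ and $\kappa$. Let $G$ be a connected reduced graph with $n\ge3$ vertices and at most $\kappa$ pins that embeds in $\Sigma$. In polynomial time we can compute a string of $O(\log n)$ bits from which $G$ and its pins can be reconstructed, up to isomorphism, in time polynomial in $n$.
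\end{lemma}

\begin{proof}
All implied constants depend only on $\Sigma$, $\kappa$ and $q$. Find a cellular embedding by Theorem~\ref{thm:Mohar}. Add a vertex at the midpoint of each edge and at the center of each face, and join each center to the midpoints of the sides of its face. The result is a complex $Q$ of $O(n)$ squares. Midpoints have degree four, and the center of $f$ has degree $|f|$.

Call a vertex of $Q$ a \emph{source} if it is pinned or its degree is not four. Declare one more vertex of $G$ to be a source. By Lemma~\ref{lem:euler}, the sum of the degrees of the sources is $O(1)$.

Consider in turn the edges at the sources. If such an edge is not yet on a track, start a new \emph{track} along it. The track goes straight through each vertex, leaving by the edge opposite to the one it entered by. It stops when it first reaches a source, or a vertex already visited by some track, possibly itself. Let $K$ be the union of the tracks, and cut the surface along $K$.

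Each piece is a connected surface with boundary, tiled by squares, with four squares at every interior vertex. At a boundary vertex it has one square or two. Indeed, all edges at a source belong to $K$, and at any other vertex of $K$ the first track to arrive passed straight through. Call a boundary vertex with one square a \emph{corner}. By the Gauss--Bonnet formula, the number of corners of a piece is four times its Euler characteristic.

Every boundary component has a corner. Otherwise it would be a closed straight walk that avoids all sources. One of its edges lies on a track, and following that track backwards would stay on the walk and reach a source.

Thus every piece has positive Euler characteristic, so it is a disc with exactly four corners. Being flat and simply connected, it has a local isometry to the plane. The boundary maps to a rectangle, traversed once. The local isometry therefore has degree one inside the rectangle and degree zero outside, and the piece is a rectangular grid.

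The sources and the ends of the tracks cut $K$ into $O(1)$ straight segments. Corners occur only at ends of segments, so there are $O(1)$ rectangles. Record the length of each segment, the sequence of oriented segments along each side of each rectangle, the positions and colors of the pins, and one source that is a vertex of $G$. This takes $O(\log n)$ bits and determines $Q$. Each square of $Q$ has a vertex of $G$ opposite a face center, and two midpoints. So the marked source determines the type of every vertex of $Q$, and hence determines $G$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $H$ be a symmetric Hadamard matrix, and let $\Sigma$ have Euler genus $\gamma$. Then $\GH_{\Sigma,\kappa}(M_H)$ is computable in polynomial time with an oracle for a difference of two $\#\mathrm P_1$ functions. In particular it is in $\FP/\mathrm{poly}$. If $4\gamma+3\kappa<8$, it is in $\FP$.
\end{theorem}

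\begin{proof}
Compute $Z_X(G)Z_Y(G)$. If it is nonzero, then $G$ is even, and Lemma~\ref{lem:reduce} leaves a product over connected reduced graphs. A component with two vertices is an edge between two pins, and is evaluated directly. If $4\gamma+3\kappa<8$, there are no other components by Lemma~\ref{lem:euler}.

In general, encode each remaining component by Lemma~\ref{lem:short}, and read its description as an integer $z\le n^{O(1)}$. Let $f(1^z)$ be the value of $Z_H$ on the graph described by $z$, or zero if $z$ describes no graph. This graph can be built in time polynomial in $z$. Every coloring has weight $\pm1$, so $f$ is a difference of two $\#\mathrm P_1$ functions. The polynomially many values of $f$ that can be queried also serve as advice.
\end{proof}

\section{The Hadamard Matrix of a Local Rule}\label{sec:2adic}

We now associate a Hadamard matrix with any local labeling rule. A color has two layers. The first layer detects the vertices whose four neighbors can be told apart. At those vertices it changes the sign of a small set of colors in the second layer. We show that this small set supplies the leading $2$-adic term.

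\subsection{Definition of the Matrix}

\begin{definition}\label{def:rule}
A \emph{local rule} consists of a finite set $\mathcal L$ of labels and a set $\mathcal A$ of pairs $(\tau,\mu)$, where $\tau\in\mathcal L$ and $\mu$ is a multiset of four labels.

Let $G$ be a simple bipartite graph in which some vertices are pinned to labels and all other vertices have degree four. Write $V$ for the set of \emph{unpinned} vertices. A labeling that extends the pins is \emph{legal} if, for each $v\in V$, the label of $v$ and the multiset of labels of its neighbors form a pair in $\mathcal A$. Let $N(G)$ be the number of legal labelings.
\end{definition}

\begin{definition}\label{def:rainbow}
Let $D=\F_2^2$, and let $d$ be a map from the vertices of $G$ to $D$ that is zero on the pins. A vertex $v\in V$ is \emph{rainbow} for $d$ if $d$ takes four distinct values on its neighbors. Let $\rho(G)$ be the number of such maps for which every $v\in V$ is rainbow.
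\end{definition}

Fix a local rule. A \emph{record} is a triple $r=(\delta,\tau,\nu)$ with $\delta\in D$, $\tau\in\mathcal L$ and $\nu:D\to\mathcal L$, such that $\tau$ and the multiset of values of $\nu$ form a pair in $\mathcal A$. The map $\nu$ is a guess for the labels of the four neighbors. For $\delta'\in D$ and $\tau'\in\mathcal L$, define $p(r;\delta',\tau')\in\F_2^D$ by
\[
p(r;\delta',\tau')_j=1\iff \delta'=j\ \text{ and }\ \tau'=\nu(j).
\]
Let $S$ be the set of pairs $(\alpha,r)$, where $\alpha\in\F_2^D$ and $r$ is a record. Define a symmetric matrix $B\in\F_2^{S\times S}$ by
\[
B_{(\alpha,r),(\alpha',r')}=\alpha\cdot p(r;\delta',\tau')+\alpha'\cdot p(r';\delta,\tau),
\]
where $r=(\delta,\tau,\nu)$ and $r'=(\delta',\tau',\nu')$.

On $U=\F_2^S\oplus\F_2^S$ take the symmetric bilinear form
\[
\langle(x,y),(x',y')\rangle=x^{\mathsf T}Bx'+x\cdot y'+y\cdot x'.
\]
It is nondegenerate, since its Gram matrix is $\left(\begin{smallmatrix}B&I\\I&0\end{smallmatrix}\right)$. For $s\in S$, let $e_s\in U$ be the corresponding unit vector of the first summand. We use the following functions, where $\mathbf 1$ is the all-ones vector.
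\begin{itemize}
\item $\eta:U\to\F_2$ is linear, vanishes on the second summand, and has $\eta(e_{(\alpha,r)})=\alpha\cdot\mathbf 1$.
\item $\psi(u,d)=1$ if $u=e_{(\alpha,r)}$ for a record $r$ with first component $d$, and $\psi(u,d)=0$ otherwise.
\item $\varphi(u,d)=\eta(u)+\psi(u,d)$ modulo two.
\item $g:D\to\F_2$ is the product of the two coordinates.
\end{itemize}

\begin{definition}\label{def:H}
The matrix $H$ of the rule is indexed by $D\times D\times U$, with
\[
H_{(z,d,u),(z',d',u')}=(-1)^{\,z\cdot d'+z'\cdot d+\langle u,u'\rangle+\varphi(u,d)g(d')+\varphi(u',d')g(d)}.
\]
A vertex pinned to the label $\tau'$ is given the color $(0,0,(0,y))$, where $y_{(\alpha,r)}=\alpha\cdot p(r;0,\tau')$.
\end{definition}

This is an iterated block construction of the kind studied by Di\c t\u a~\cite{Dita}.

\begin{lemma}\label{lem:hadamard}
$H$ is a symmetric Hadamard matrix.
\end{lemma}

\begin{proof}
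Symmetry is clear. Consider the inner product of the rows $(z,d,u)$ and $(\tilde z,\tilde d,\tilde u)$. The sum over $z'$ vanishes unless $d=\tilde d$. In that case the terms $\varphi(u',d')g(d)$ cancel, and the sum over $u'$ vanishes unless $u=\tilde u$. In that case the terms $\varphi(u,d)g(d')$ cancel, and the sum over $d'$ vanishes unless $z=\tilde z$.
\end{proof}

\subsection{The Leading 2-adic Term}

\begin{theorem}\label{thm:2adic}
Suppose $|S|\ge21$. For every $G$ as in Definition~\ref{def:rule}, the number $2^{-7|V|}Z_H(G)$ is an integer, and
\[
2^{-7|V|}Z_H(G)\equiv(-1)^{|V|}\rho(G)\,N(G)\pmod{2^{|S|-21}}.
\]
\end{theorem}

\begin{proof}
A pinned color has $z=0$, $d=0$ and $\varphi=0$. So the weight of a coloring is $-1$ raised to the power
\[
\sum_{v\in V}z_v\cdot\sum_{w\sim v}d_w\ +\ \sum_{vw\in E}\langle u_v,u_w\rangle\ +\ \sum_{v\in V}\varphi(u_v,d_v)\sum_{w\sim v}g(d_w).
\]
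Summing over the $z_v$ gives a factor $4^{|V|}$ and imposes $\sum_{w\sim v}d_w=0$ for every $v\in V$. Let $\mathcal D$ be the set of maps $d$ that satisfy these equations. It contains all the maps counted by $\rho(G)$.

Four elements of $D$ with sum zero are either all distinct or form two equal pairs. The sum of $g$ over them is $1$ in the first case and $0$ in the second. So for $d\in\mathcal D$, the term $\varphi(u_v,d_v)$ is present exactly when $v$ belongs to the set $V_d$ of rainbow vertices. Write $(-1)^\psi=1-2\psi$ at each such vertex and expand:
\begin{equation}\label{eq:expand}
Z_H(G)=4^{|V|}\sum_{d\in\mathcal D}\ \sum_{C\subseteq V_d}(-2)^{|C|}F(d,C),
\end{equation}
where
\[
F(d,C)=\sum_u(-1)^{\sum_{vw\in E}\langle u_v,u_w\rangle+\sum_{v\in V_d}\eta(u_v)}.
\]
In the last sum, $u_v$ ranges over $U$ if $v\in V\setminus C$. If $v\in C$, it ranges over the vectors $e_{(\alpha_v,r_v)}$ for which $r_v=(d_v,\tau_v,\nu_v)$.

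\emph{The terms with $C=V$.} Here $V_d=V$, so there are $\rho(G)$ such terms. The exponent in $F(d,V)$ is
\[
\sum_{v\in V}\alpha_v\cdot\Bigl(\mathbf 1+\sum_{w\sim v}p(r_v;d_w,\tau_w)\Bigr),
\]
where $\tau_w$ is the prescribed label if $w$ is pinned. For each $j\in D$, exactly one neighbor $w$ of $v$ has $d_w=j$. So the sum over $\alpha_v$ is $16$ if $\nu_v(d_w)=\tau_w$ for all four neighbors, and is zero otherwise. The choices of records that satisfy these conditions correspond bijectively to the legal labelings. Hence
\[
(-2)^{|V|}F(d,V)=(-1)^{|V|}\,2^{5|V|}N(G).
\]

\emph{The other terms.} Let $W=V\setminus C$ be nonempty. Let $W_1$ be the larger of the intersections of $W$ with the two sides of $G$. Let $C_1$ be the set of vertices of $C$ with no neighbor in $W$. Then
\[
|W_1|\ge|W|/2,\qquad |C_1|\ge|V|-5|W|.
\]
Fix all variables except $u_v$ for $v\in W_1$ and $\alpha_v$ for $v\in C_1$. We claim that the exponent in $F(d,C)$ is an affine function of these remaining variables. An edge that meets $W$ has no end in $C_1$ and at most one end in $W_1$, so its term is affine. An edge that avoids $W$ contributes an entry of $B$, or an inner product with a pinned vector. With the records fixed, both are linear in the $\alpha$'s. The terms $\eta(u_v)$ are affine as well.

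The sum of $(-1)^{\ell}$ over $\F_2^t$ is $0$ or $\pm2^t$ when $\ell$ is affine. So $(-2)^{|C|}F(d,C)$ is divisible by $2$ to the power
\[
|C|+2|S|\,|W_1|+4|C_1|\ \ge\ 5|V|+(|S|-21)|W|\ \ge\ 5|V|+|S|-21.
\]
Substituting both estimates in \eqref{eq:expand} proves the theorem.
\end{proof}

\section{Rainbow Maps on Two Families of Lattices}\label{sec:lattices}

To read $N(G)$ from Theorem~\ref{thm:2adic}, we need $\rho(G)$ to be divisible by only a bounded power of two. In this section we compute it for a family of toroidal graphs and a family of planar graphs with four pins.

\begin{definition}\label{def:lattices}
Let $\GG$ be the graph on $\Z^2\cup(\Z+\frac12)^2$ in which two points are adjacent if they differ by $(\pm\frac12,\pm\frac12)$. This is a square lattice, and its two sides are the integral and the half-integral points. Let $a,b,m,n\ge4$ be even.
\begin{enumerate}
\item The \emph{torus} $T_{a,b}$ is the quotient of $\GG$ by the translation group $\Gamma=a\Z\times b\Z$.
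\item The \emph{pillow} $P_{m,n}$ is the quotient of $\GG$ by the group $\Gamma$ generated by the half-turns about the points of $m\Z\times n\Z$. Its pins are the images of $(0,0)$, $(m,0)$, $(0,n)$ and $(m,n)$.
\end{enumerate}
\end{definition}

Both graphs are simple, connected and bipartite. The torus is $4$-regular and has $2ab$ vertices. The pillow is planar: it is drawn on two copies of the rectangle $[0,m]\times[0,n]$ sewn together along their boundary. Its pins have degree two and its other vertices have degree four. We identify a function on either quotient with a $\Gamma$-invariant function on $\GG$.

\begin{lemma}\label{lem:rho}
Let $\theta(a,b)=6\,(2^{a-2}+2^{b-2}-1)$. Then
\[
\rho(T_{a,b})=\bigl(4\,\theta(a,b)\bigr)^2,\qquad \rho(P_{m,n})=24\,\theta(m,n).
\]
In particular, these numbers are odd multiples of $2^6$ and $2^4$, respectively.
\end{lemma}

\begin{proof}
The restrictions of $d$ to the two sides of $\GG$ are independent. Each side is a translate of $\Z^2$, and the vertices of the other side are the centers of its unit squares. Suppose the four values on every unit square sum to zero. Then the horizontal increments $\lambda_i$ depend only on the column, and the vertical increments $\mu_j$ depend only on the row. The square in column $i$ and row $j$ has four distinct values if and only if $\lambda_i$ and $\mu_j$ are nonzero and different.

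We first count the pairs of sequences $(\lambda_i)$ and $(\mu_j)$, of even lengths $a$ and $b$, that satisfy this condition for all $i,j$ and both have sum zero. There are only three nonzero vectors, so one of the two sequences is constant. If $\lambda$ is constant, then $\mu$ takes each of the other two values an even number of times, which gives $3\cdot2^{b-1}$ pairs. Six pairs have both sequences constant. The total is $3\cdot2^{a-1}+3\cdot2^{b-1}-6=\theta(a,b)$.

On the torus, each side is determined by such a pair and one initial value. This gives the first formula.

On the integral side of the pillow, invariance says that the increments are symmetric about the multiples of $m$ and of $n$, respectively. So the map is determined by $m$ horizontal and $n$ vertical increments, starting from the value zero at the origin. It vanishes at all four pins exactly when both sequences have sum zero. There are $\theta(m,n)$ choices.

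On the half-integral side, the squares centered at lifts of pins need not have distinct values. They still sum to zero, since invariance makes opposite values equal. Index the increments by the integral centers of the squares. Invariance is then equivalent to the same symmetry of the increments, together with
\[
\lambda_0=\lambda_m=\mu_0=\mu_n.
\]
For $0<i<m$ and $0<j<n$, the conditions at $(i,0)$, $(0,j)$ and $(i,j)$ say that $\lambda_0,\lambda_i,\mu_j$ are the three nonzero vectors in some order. So $\lambda_i$ and $\mu_j$ are constant in these ranges. There are six orders and four initial values, which gives the factor $24$.
\end{proof}

\section{A Local Rule Whose Solutions Are Computations}\label{sec:rule}

A local rule sees only a multiset of neighbors, so it has no directions, and it cannot tell where a computation should begin. In this section we design a rule whose legal labelings consist of rectangular regions on a blank background. Each region recovers its own directions from coordinates modulo three. Each also carries a freely chosen tag, so that unwanted labelings occur in multiples of a large power of two.

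\subsection{The Machine}

We use nondeterministic one-tape machines that start at the left end of a blank tape of $k$ squares. They can sense the two ends and never move past them. The accepting state has a single transition, which changes nothing.

\begin{lemma}\label{lem:machine}
There are such a machine and a polynomial $t$ with the following properties. Here $\acc(k)$ is its number of accepting computations on $k$ squares.
\begin{enumerate}
\item Every computation accepts or rejects within $t(k)$ steps.
\item The machine accepts only if $k\equiv3\pmod4$, and only after visiting all $k$ squares.
\item For each $L\in\parP_1$ there is a polynomial-time map $1^h\mapsto1^k$, with $k\ge7$ and $k\equiv3\pmod4$, such that $1^h\in L$ if and only if $\acc(k)$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
The machine scans its tape and computes $k$ in binary. It rejects unless $k\equiv3\pmod4$. It then decodes $(k-3)/4$ as a quadruple $(i,h,s,p)$, using a polynomially bounded pairing function whose value is at least each of its arguments. It simulates the $i$-th nondeterministic machine on $1^h$ for $s$ steps, branching exactly as that machine does, and rejects if it runs out of space. For a given $L$, fix $i$, let $s$ be the polynomial time bound, and let the padding $p$ be a large enough polynomial in $h$.
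\end{proof}

A \emph{tableau} of width $k$ and height $l$ lists the configurations of a computation at times $0,\dots,l-1$, from bottom to top, and ends in the accepting state. Each \emph{symbol} in it is a tape letter, possibly together with the head. The head carries its state and its next transition. Let $\acc(k,l)$ be the number of tableaux. By Lemma~\ref{lem:machine},
\begin{equation}\label{eq:acc}
\acc(k,l)=\acc(k)\ \text{ if } l>t(k),\qquad \acc(k,l)=0\ \text{ if } l<k.
\end{equation}

As in the Cook--Levin theorem, a rectangular array of symbols is a tableau if and only if each entry satisfies the following \emph{tableau condition}. An entry of the bottom row is blank, and carries the head in the initial state exactly when it is leftmost. Any higher entry agrees with the effect of the transition written in the row below. A written transition is available in its situation. A head in the top row is accepting. This condition depends only on the entry, its eight neighbors, and which of them lie outside the array.

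\subsection{Definition of the Rule}

A \emph{cell} consists of a symbol, a coordinate $\xi\in(\Z/3)^2$, a \emph{kind} that is either free or anchored, and a \emph{tag} in $\{0,\dots,2^{16}-1\}$. There are also five \emph{outside} labels: the blank $\square$, and four stars named after the diagonal directions $(\pm1,\pm1)$.

\begin{definition}\label{def:pattern}
A \emph{pattern} is an array indexed by $\{-1,0,1\}^2$ that satisfies the following conditions.
\begin{enumerate}
\item Its cells occupy a set $I\times J$, where $I$ and $J$ are intervals that contain $0$ and have at least two elements. It is a \emph{corner pattern} if $|I|=|J|=2$. All other entries are $\square$, with one exception: in a corner pattern with anchored center, the entry $(i,j)$ with $i\notin I$ and $j\notin J$ is the star named $(i,j)$.
\item The cell at $(i,j)$ has the kind and tag of the center, and has coordinate $\xi+(i,j)$, where $\xi=(\xi_1,\xi_2)$ is the coordinate of the center. Moreover, $\xi_1=0$ if $-1\notin I$, and $\xi_2=0$ if $-1\notin J$.
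\item The tableau condition holds at the center.
\item In a corner pattern, the tag is less than $2^8$ if the center is free, and is $0$ if the center is anchored.
\end{enumerate}
The \emph{windows} of a pattern are its four contiguous $2\times2$ subarrays. A window is \emph{full} if it consists of four cells.
\end{definition}

Every pattern has a full window, and the cells of a pattern are pairwise distinct because their coordinates differ.

\begin{definition}\label{def:therule}
The labels of our rule are the cells, the outside labels, and the windows of patterns. The rule imposes the following at an unpinned vertex.
\begin{enumerate}
\item A vertex labeled $\square$ may have any neighbors.
\item No vertex may be labeled by a star.
\item The neighbors of a window carry exactly its four entries.
\item The neighbors of a cell carry exactly the four windows of some pattern centered at that cell.
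\end{enumerate}
On the pillow, we pin $(0,0)$, $(m,0)$, $(0,n)$ and $(m,n)$ to the stars named $(-1,-1)$, $(1,-1)$, $(-1,1)$ and $(1,1)$, respectively.
\end{definition}

\subsection{The Structure of Legal Labelings}

Fix a legal labeling of a torus or a pillow, and lift it to $\GG$. The rule holds at every vertex except the lifts of pins. A \emph{frame} is one of the eight linear symmetries of $\Z^2$.

\begin{lemma}\label{lem:frame}
If $c$ is labeled by a cell, then there is a unique frame $\phi$ such that the labels of the points $c+\phi(i,j)$, for $i,j\in\{-1,0,1\}$, form a pattern. The neighbors of $c$ carry the windows of this pattern in the corresponding positions.
\end{lemma}

\begin{proof}
Let $A$ be a pattern whose windows label the neighbors of $c$. Two neighbors $w,w'$ that are consecutive around $c$ have exactly one other common neighbor $c'$. Its label is an entry of both windows. It is not the label of $c$, which occurs only once in each window.

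Suppose $w$ carries a full window. Then $c'$ is a cell, so the windows at $w$ and $w'$ overlap in $A$ outside the center. Thus the two neighbors of $c$ next to $w$ carry the two windows next to that of $w$ in $A$. So for some frame $\phi$, all four windows occupy their proper positions.

Now let $w,w'$ be any consecutive neighbors. Their windows share one position of $A$ other than the center. If that entry is $\square$, then $\square$ is their only common entry besides the center, so $c'$ is labeled $\square$. If that entry is a cell, then one of the two windows is full, so $c'$ is labeled by that cell. We have now identified three neighbors of each window, and the fourth carries the remaining entry. So $A$ appears around $c$ in the frame $\phi$.

The coordinates on a $2\times2$ block of cells determine $\phi$, because $1\ne-1$ modulo three.
\end{proof}

Join two vertices labeled by cells if they differ by $(\pm1,0)$ or $(0,\pm1)$, and call the resulting connected components \emph{regions}. A region \emph{has a corner} if one of its vertices has a corner pattern.

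\begin{lemma}\label{lem:region}
The frame, kind and tag are constant on each region. In that frame, the region is a product of two intervals, possibly infinite. A finite region carries a tableau, and its coordinates are determined by its frame. It is surrounded by a ring of blanks, except that the four corners of the ring are the corresponding stars if the region is anchored.
\end{lemma}

\begin{proof}
Two joined cells lie in a common $2\times2$ block of cells, which determines the frames of both. The kind and tag agree by Definition~\ref{def:pattern}.

Suppose $(i,j)$ and $(i,j+1)$ belong to the region. The cells of a pattern form a product set, so $(i+1,j)$ belongs to the region if and only if $(i+1,j+1)$ does. The same holds with $i-1$ in place of $i+1$. By induction, the maximal horizontal runs through the two vertices cover the same interval. Since the region is connected, it is a product of intervals. The remaining claims follow from conditions (1)--(3) of Definition~\ref{def:pattern}.
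\end{proof}

Every window has a cell among its entries, so it is adjacent to a cell. By Lemma~\ref{lem:frame}, its label is determined by the cells around it, and all its cells belong to one region. Every vertex that is not a cell, a window or a pin is labeled $\square$.

Call two legal labelings \emph{similar} if they differ only in tags. Tags can be chosen independently on the $\Gamma$-orbits of regions. So the size of a similarity class is the product, over these orbits, of
\begin{equation}\label{eq:tags}
\begin{cases}
2^{16}&\text{if the region has no corner},\\
2^{8}&\text{if it is free and has a corner},\\
1&\text{if it is anchored and has a corner}.
\end{cases}
\end{equation}

\subsection{Counting Legal Labelings}

Put
\[
\Phi(a,b)=\sum_{2\le k<a}\ \sum_{2\le l<b}\acc(k,l).
\]

\begin{lemma}\label{lem:torus}
$N(T_{a,b})\equiv1+2^{11}ab\,\bigl(\Phi(a,b)+\Phi(b,a)\bigr)\pmod{2^{16}}$.
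\end{lemma}

\begin{proof}
The torus has no pins and hence no stars. So every region with a corner is free. By \eqref{eq:tags}, only two types of labeling matter modulo $2^{16}$: the one with no region, and those with a single orbit of regions that has a corner.

In a region with a corner, each of the two intervals has an end. The vertex just beyond that end is blank, and so are its translates under $\Gamma$. Hence the region is finite, with fewer than $a$ vertices horizontally and fewer than $b$ vertically. Conversely, any tableau placed in such a rectangle, with its windows and with blanks elsewhere, gives a legal labeling.

There are $2ab$ positions for the first cell of the bottom row of the tableau, and $2^8$ tags. Four of the eight frames preserve the axes, and each allows $\Phi(a,b)$ tableaux. The other four exchange the axes, and each allows $\Phi(b,a)$ tableaux.
\end{proof}

\begin{lemma}\label{lem:pillow}
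$N(P_{m,n})\equiv1+\acc(m-1,n-1)\pmod2$.
\end{lemma}

\begin{proof}
By \eqref{eq:tags}, it suffices to count the labelings in which every region is anchored and has a corner. The star at such a corner is a point of $m\Z\times n\Z$. Follow the border of the region horizontally from this star. It consists of blanks until the region ends, and then there is another star. Stars occur exactly at the points of $m\Z\times n\Z$, so the region ends after exactly $m-1$ cells. Likewise it has $n-1$ cells vertically.

Thus the region fills the interior of one rectangle of the grid $m\Z\times n\Z$. These rectangles form two $\Gamma$-orbits, the two faces of the pillow. On each face, exactly one frame puts the four stars in their named positions, and it gives width $m-1$ and height $n-1$. The faces share only blanks and pins. So each face is, independently of the other, either blank or filled by a tableau with tag $0$. The count is $(1+\acc(m-1,n-1))^2$.
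\end{proof}

\section{Completing the Proof}\label{sec:complete}

Let $H$ be the matrix of the rule in Definition~\ref{def:therule}, and let $M=M_H$. By Lemma~\ref{lem:hadamard}, $M$ is symmetric with entries in $\{-1,0,1\}$.

\begin{lemma}\label{lem:extract}
If $G$ is a torus or a pillow, then $N(G)$ modulo $2^{16}$ can be computed in polynomial time from one value of $Z_M$ on $G$.
\end{lemma}

\begin{proof}
On the torus, $Z_M(G)=2^{|V|+1}Z_H(G)$. On the pillow, give each pin the first color of $X$, the first color of $Y$, and the color of $H$ prescribed by Definition~\ref{def:H}. All four pins lie on the same side, so $Z_M(G)=2^{|V|}Z_H(G)$. In both cases we obtain $Z_H(G)$.

The label $\square$ allows every neighborhood, so $|S|\ge16\cdot4\cdot|\mathcal L|^4>43$. Theorem~\ref{thm:2adic} therefore gives $\rho(G)N(G)$ modulo $2^{22}$. By Lemma~\ref{lem:rho}, $\rho(G)$ is a known odd multiple of $2^6$ or $2^4$. Dividing by it gives $N(G)$ modulo $2^{16}$.
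\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Theorem~\ref{thm:upper}. For the other parts, Lemma~\ref{lem:machine} shows that it suffices to compute the parity of $\acc(k)$ in time polynomial in $k$, for $k\ge7$ with $k\equiv3\pmod4$.

For part (3), let $m=k+1$, and let $n\ge t(k)+4$ be even and polynomially bounded. Lemmas~\ref{lem:extract} and~\ref{lem:pillow}, together with \eqref{eq:acc}, give the parity of $\acc(k)$ from one query on the planar graph $P_{m,n}$ with four pins.

For part (2), put $\Psi(a,b)=\Phi(a,b)+\Phi(b,a)$. If $a\equiv b\equiv2\pmod4$, then $2^{11}ab$ is an odd multiple of $2^{13}$. So Lemmas~\ref{lem:extract} and~\ref{lem:torus} give $\Psi(a,b)$ modulo $8$ from one query on $T_{a,b}$.

Let $a=k-1$, and choose a polynomially bounded $b\equiv2\pmod4$ with $b>t(k)$ and $b\ge a+4$. For $a'\in\{a,a+4\}$, the second part of \eqref{eq:acc} gives $\Phi(b+4,a')=\Phi(b,a')$. Hence
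\begin{align*}
\Psi(a+4,b+4)-\Psi(a+4,b)-\Psi(a,b+4)+\Psi(a,b)
&=\sum_{a\le k'<a+4}\ \sum_{b\le l<b+4}\acc(k',l)\\
&=4\acc(k).
\end{align*}
The last equality holds because $k$ is the only width in this range that is $3$ modulo $4$. Four toroidal queries give the left side modulo $8$, and therefore the parity of $\acc(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodichotomy}]
Every planar graph embeds in every surface. Every surface other than the sphere, the projective plane and the Klein bottle is a connected sum with a torus, so every toroidal graph embeds in it. Thus, in both cases, $\GH_{\Sigma,\kappa}(M)$ is $\parP_1$-hard by Theorem~\ref{thm:main}. If it were in $\FP$, we would have $\mathrm E=\oplus\mathrm E$.

The problem is also in $\FP/\mathrm{poly}$. If it were NP-hard, and in particular if it were \#P-hard, then $\mathrm{NP}\subseteq\mathrm P/\mathrm{poly}$. The polynomial hierarchy would then collapse by Theorem~\ref{thm:KL}.
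\end{proof}

\appendix

\section{Negative Entries Are Necessary}\label{app:nonneg}

For comparison, we record that neither handles nor pins affect the nonnegative classification. This is a direct consequence of known results.

\begin{proposition}
Let $M$ be symmetric with nonnegative algebraic entries. Either $\GH_{\Sigma,\kappa}(M)$ is in $\FP$ for all $\Sigma$ and $\kappa$, or it is \#P-hard for all $\Sigma$ and $\kappa$.
\end{proposition}

\begin{proof}
If $\PlGH(M)$ is \#P-hard, then so is every $\GH_{\Sigma,\kappa}(M)$. Otherwise, by~\cite{CT,LM}, each nonzero connected component of $M$ is, up to a permutation, a tensor product of Ising matrices $\left(\begin{smallmatrix}x&y\\y&x\end{smallmatrix}\right)$ and one matrix of the form $ww^{\mathsf T}$ or $\left(\begin{smallmatrix}0&uv^{\mathsf T}\\vu^{\mathsf T}&0\end{smallmatrix}\right)$. We may assume that the input is connected, and treat each component and each tensor factor separately. The last factor is evaluated by independent sums at the vertices, with or without pins.

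For an Ising factor, use spins $\sigma_v\in\{1,-1\}$ and write each pin as $(1\pm\sigma_v)/2$. Expanding gives at most $2^\kappa$ sums, each with an extra factor $\prod_{v\in A}\sigma_v$. Such a sum vanishes if $|A|$ is odd. If $|A|$ is even, join its vertices in pairs by paths, and write the extra factor as a product of terms $\sigma_u\sigma_v$ along their edges. Absorbing these terms into the edge weights gives a zero-field Ising partition function with edge-dependent couplings. On a fixed surface this is computable in polynomial time~\cite{GL,Tesler}.
\end{proof}

\end{document}
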